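# Moduli spaces of polarized manifolds of K3$^{[n]}$-type which are of general type

Claude

*Autonomous unpublished manuscript*

## Introduction

In 2007 Gritsenko, Hulek and Sankaran proved that the moduli space of K3 surfaces of degree $2d$ is of general type for $d>61$ [GHS1]. They constructed a cusp form of small weight as a quasi-pullback of Borcherds' form of weight 12. One would like to have a result of the same precision for hyperkähler manifolds of K3$^{[n]}$-type. Their moduli spaces have dimension 20 and depend on $n$, on the degree $2d$ and on the divisibility $\gamma$ of the polarization.

For $n=2$ such results are known, see [GHS3] for $\gamma=1$ and [BBBF] for $\gamma=2$. For larger $n$ the best explicit results are due to Barros, Beri, Brakkee and Flapan [BBBF]. If $\gamma\ge3$ they obtain general type, with some exceptions, for
$$d\ge6\gamma^2\bigl(n+3+\sqrt{2(n-1)}\bigr)^2 .$$
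For $\gamma=1$ they treat about one half of all pairs $(n,d)$, and for $\gamma=2$ the case where $n-1$ is an odd square. A theorem of Ma [Ma1] implies that for $\gamma\ge3$ the moduli spaces which are not of general type fall into finitely many birational classes. For $\gamma=1,2$ the modular group is larger, and the same statement is posed in [BBBF] as an open problem.

In this paper we treat all $n,d,\gamma$ together. A component of the moduli space determines a positive definite binary form $T=[a,b,c]=ax^2+bxy+cy^2$ with
$$\Delta:=4ac-b^2=4d(n-1)/\gamma^2 .$$
We prove (Theorem 6.3):

*The component is of general type if $\Delta>52$. With at most seven exceptional forms, this holds already for $\Delta>36$.*

This solves the problem of [BBBF] with an explicit bound. For example, all moduli spaces with $\gamma=1$ and $n\ge15$ are of general type. The bound cannot be lowered much, because we also prove (Theorem 7.2):

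*For $n=4$, $2d=6$, $\gamma=1$, where $\Delta=36$, the moduli space has Kodaira dimension zero.*

For the first result we take the product of the quasi-pullbacks for all embeddings of $T$ into $E_8$. Its weight and its zeros are controlled by Siegel's formula. Only eight embeddings have to be written down.

## 1. Lattices and moduli spaces

For an even lattice $M$ we write $q(x)=(x,x)/2$ and denote the dual lattice by $M'$. The hyperbolic plane is $U$. If $M$ is definite, $\rho(M)$ is the number of pairs $\pm r$ of its roots.

Let $n\ge2$. The second cohomology of a manifold of K3$^{[n]}$-type is the orthogonal complement of a primitive vector $v\in\mathrm{II}_{4,20}$ with $q(v)=n-1$. Let $h$ be a primitive polarization with $q(h)=d$ and divisibility $\gamma$. We denote by $T$ the primitive closure of $\mathbb Zv+\mathbb Zh$. It contains this lattice with index $\gamma$ and has determinant $\Delta$. Its orthogonal complement is
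$$L\cong2U\oplus2E_8(-1)\oplus T(-1),$$
and we identify $A:=L'/L$ with $T'/T$, see [Ni].

Let $G\subset\mathrm O(A)$ be the image of the group of isometries of $T$ which preserve $\pm v$ and $\pm h$. It consists of $\pm1$ and, if $\gamma\le2$, of the reflections along $v$ and $h$. Let $\Gamma\subset\mathrm O^+(L)$ be the inverse image of $G$, and let $\Gamma_0$ be the discriminant kernel. By the theorems of Verbitsky and Markman ([Ve], [Mar], cf. [BBBF]) the component of the moduli space is a Zariski open subset of $\mathcal H/\Gamma$. Here $\mathcal H$ is the domain of type IV attached to $L$.

For $\mu\in A$ the Heegner divisor $H(m,\mu)$ is the union of all $z^\perp$ with $z\in\mu+L$ and $q(z)=-m$. We call $H(1,0)$ the *root divisor*. The ramification divisor of $\mathcal H\to\mathcal H/\Gamma$ consists of the *mirrors* of the reflections in $\Gamma$ [GHS1]. For $g\in G$ we put
$$k(g)=\#(g-1)A .$$

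**1.1 Lemma.** *One has $k(-1)\ge\Delta/4$. If $g$ is the reflection along a primitive $w\in T$, then $(g-1)A$ is generated by $w/q(w)$, and $k(g)=q(w)$. Every mirror is contained in some $H(1/k(g),\mu)$, where $g\in G$ and $\mu$ generates $(g-1)A$.*

*Proof.* The first statement holds because $A$ has two generators. Consider an integral reflection $y\mapsto y-(y,w)w/q(w)$ along a primitive vector $w$ of any even lattice. Then $w/q(w)$ lies in the dual lattice, and its class has order $|q(w)|$. Moreover $(y,w)$ takes all integral values on the dual lattice. Apply this to $T$ and to $L$. $\square$

A primitive isotropic vector $e\in L$ defines a cusp. The *translations* at this cusp are the maps
$$y\mapsto y+(y,e)x-(y,x)e-q(x)(y,e)e,\qquad x\in(e^\perp/\mathbb Ze)\otimes\mathbb Q .$$
We identify such a map with $x$. It belongs to $\Gamma_0$ precisely when $x\in e^\perp/\mathbb Ze$ [Ma2]. The group $\Gamma$ may contain more translations. We put $\beta=2$ if $k(g)=4$ for some $g\in G$, and $\beta=1$ otherwise.

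**1.2 Lemma.** *Assume $\Delta>16$. If $t\in\Gamma$ is a translation, then $t^\beta\in\Gamma_0$.*

*Proof.* Since $G$ is killed by 2, we have $t^2\in\Gamma_0$. Assume that $t$ acts on $A$ as $g\ne1$. We have to show $k(g)=4$.

Let $e^*$ be the primitive vector of $L'$ on the ray of $e$, and let $I\subset A$ be the subgroup which it generates. In the even lattice $L+\mathbb Ze^*$ the vector $e^*$ has divisibility one. The formula above then shows that $t$ acts trivially on the discriminant group $I^\perp/I$ of this lattice. It also fixes $I$.

If $g=-1$, it follows that $\#I\le2$ and $\#(I^\perp/I)\le4$, hence $\Delta\le16$. So $g$ is a reflection along some $w\in T$. From $4(g-1)=(g-1)^3=0$ we get $k(g)\in\{2,4\}$.

Suppose $k(g)=2$ and put $\mu=w/2$. Since $g$ fixes $I$, we have $\mu\in I^\perp$. Since $\mu$ is not isotropic, we have $\mu\notin I$. Hence some $y\in I^\perp$ is not orthogonal to $\mu$. Then $gy-y=\mu\notin I$, a contradiction. $\square$

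## 2. Pluricanonical forms

By a *form* we understand a formal product, with non-negative rational exponents, of non-zero holomorphic modular forms on subgroups of finite index. Weights and vanishing orders are extended linearly.

Let $\sum a(\ell)e^{2\pi i(\ell,Z)}$ be the expansion of a modular form $F$ at a cusp, and let $x\ne0$ be a translation in the closed positive cone. We put
$$\nu_x(F)=\min\{(\ell,x);\ a(\ell)\ne0\}.$$
This number is additive in $F$, and it is non-negative by Koecher's principle. The *boundary order* of a form with respect to a group is the infimum of $\nu_x$ over all cusps and all such translations in that group.

We need the following version of the criterion of [GHS1].

**2.1 Proposition.** *Let $F$ be a form of weight $w$ which has order at least 1 along every mirror and boundary order at least 1 with respect to $\Gamma$. If $w<20$, then $\mathcal H/\Gamma$ is of general type. If $w=20$, its Kodaira dimension is non-negative.*

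*Proof.* We multiply a power of $F$ with its conjugates under $\Gamma$. This gives a modular form $F_1$ on $\Gamma$ with trivial character, of weight $wj$ for some even $j$, for which all the orders in question are at least $j$.

Let $F_2$ be any modular form on $\Gamma$ of weight $(20-w)ij$. Then $F_1^iF_2\,(dZ)^{\otimes ij}$ is regular at the general points of the branch divisor and of the toroidal boundary divisors. Here we use $-1\in\Gamma$, see [Ma2]. There is a toroidal compactification with canonical singularities ([GHS1], completed in [Ma1]), so the tensor extends to a smooth projective model. For $w<20$ the dimension of the space of all $F_2$ grows like $i^{20}$. $\square$

## 3. Virtual weights

Let $M$ be an even lattice of signature $(2,l)$, $l\ge3$. Let $Z$ be a divisor on its domain which is invariant under a subgroup of finite index. We divide the volume of the quotient of $Z$ by that of the modular variety, both measured with the Chern form of the bundle of weight one. Using a term from [FS], we call this ratio the *virtual weight* $\operatorname{vw}(Z)$. The divisor of a meromorphic modular form of weight $w$ has virtual weight $w$.

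Let $M$ have rank $r$ and be either positive definite or of signature $(2,l)$. Put
$$E_M(m,\mu)=\frac{(2\pi)^{r/2}\,m^{r/2-1}}{\Gamma(r/2)\sqrt{|\det M|}}\prod_p\delta_p(m,\mu).$$
Here $\delta_p$ is the $p$-adic density of the solutions $z\in\mu+M\otimes\mathbb Z_p$ of $q(z)=m$ in the definite case, and of $q(z)=-m$ in the indefinite case. We always assume that this equation holds modulo 1. We use two known theorems.

1) For signature $(2,l)$, the sum of the $z^\perp$ over all $z\in\mu+M$ with $q(z)=-m$ has virtual weight $E_M(m,\mu)$ ([BKü], [Ku], with [BK]). By Möbius inversion the same holds for the vectors which are primitive in $M'$, with the corresponding densities.

2) Let $M$ be definite and $r\ge5$. The number of $z\in\mu+M$ with $q(z)=m$, averaged over the genus, is $E_M(m,\mu)$ ([Si], [We]). The lattices of the genus are taken together with an identification of their discriminant forms and are weighted by their masses.

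Suppose that $M\otimes\mathbb Z_p=sU\oplus M_0$ with $s\ge2$. The density of $c\in\mathbb Z_p$ in $sU$ is $(1-p^{-s})\sum_{p^i\mid c}p^{i(1-s)}$. Hence
$$\delta_p=(1-p^{-s})\sum_{i\ge0}p^{i(1-s)}P_i,\tag{1}$$
where $P_i$ is the probability that an element of $\mu+M_0$ solves the equation modulo $p^i$. If the same $s$ works for all $p$, we get
$$1/\zeta(s)\le\prod_p\delta_p\le\zeta(s-1).\tag{2}$$
The lower bound remains true for primitive vectors, since the primitive solutions in $sU$ have density at least $1-p^{-s}$. If $M'/M$ has $\lambda$ generators, one can take $s=\lfloor(r-\lambda-1)/2\rfloor$.

For $L$ one can take $s=10$. So 1.1 and (2) give:

**3.1 Lemma.** *The union $Z$ of the mirrors outside the root divisor satisfies*
$$\operatorname{vw}(Z)\le\frac{83.2}{\sqrt\Delta}\sum_{g\ne1}\frac{k(g)-1}{k(g)^{10}}.$$

The next lemma is the estimate of the reflective obstruction which is used in [GHS2] and [Ma1].

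**3.2 Lemma.** *Let $\sigma>0$ be rational. If $\operatorname{vw}(Z)(1+1/\sigma)^{20}<1$, there is a form of weight $\sigma$ which has order at least 1 along $Z$.*

*Proof.* Take a neat subgroup of finite index. The space of modular forms of weight $w$ has dimension $\sim cw^{20}/20!$ for some $c>0$. The corresponding spaces on the components of $Z$ have total dimension $\sim c\operatorname{vw}(Z)w^{19}/19!$. If a modular form of weight $\sigma j$ vanishes to order $i$ along a component, its $i$-th Taylor coefficient is modular of weight $\sigma j+i$. So vanishing to order $j$ imposes asymptotically at most
$$c\operatorname{vw}(Z)\bigl((\sigma+1)^{20}-\sigma^{20}\bigr)j^{20}/20!$$
conditions. This is less than $c\,\sigma^{20}j^{20}/20!$. $\square$

## 4. Quasi-pullbacks

We recall the properties of Borcherds' form $\Phi$ for $\mathrm{II}_{2,26}$ [Bo]. It has weight 12. Its zeros are the hyperplanes of the roots, and they are simple. Its Fourier exponents at any cusp are positive multiples of primitive isotropic vectors of $\mathrm{II}_{1,25}$ which are orthogonal to no root.

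Let $N\subset\mathrm{II}_{2,26}$ be primitive and negative definite. We divide $\Phi$ by the linear forms of the positive roots of $N$ and restrict to the domain of $N^\perp$. This gives the quasi-pullback $F_N$ of weight $12+\rho(N)$ [BKPS]. Its order along a prime divisor is the number of pairs of roots whose hyperplane cuts out this divisor.

A primitive embedding $T\to E_8$ with orthogonal complement $K$ gives an embedding $L\to\mathrm{II}_{2,26}$ with complement $K(-1)$. It identifies $A$ with $K'/K$. We write $F_K$ for the quasi-pullback. The description of the zeros shows:

**4.1 Lemma.** *The form $F_K$ vanishes along the root divisor. For $0<m<1$ its order along each component of $H(m,\mu)$ is at least the number of $y\in\mu+K$ with $q(y)=1-m$.*

It is known that $F_K$ is a cusp form if $K$ has a root. We need a quantitative statement.

**4.2 Lemma.** *The boundary order of $F_K$ with respect to $\Gamma_0$ is at least $\rho(K)/3$. It is at least 2 if $K$ contains $A_2$.*

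*Proof.* We may assume that $K$ has roots. Let $r_c$ and $h_c$ be the ranks and the Coxeter numbers of the components of its root system. Then $\rho(K)=\sum r_ch_c/2$ and $\sum r_c\le6$.

A translation $x$ in $\Gamma_0$ is a vector of $\mathrm{II}_{1,25}$ which is orthogonal to $K$. The exponents of $F_K$ are projections of exponents of $\Phi$. So it is enough to estimate $(\omega,x)$, where $\omega$ is an isotropic lattice vector in the closed positive cone which is orthogonal to no root.

Assume first that $(x,x)>0$. The projection of $\omega$ to the span of the roots of $K$ is a regular integral weight. So it is at least as long as the Weyl vector, whose squared length is $\sum r_ch_c(h_c+1)/12$. Since $\omega$ is isotropic, the complementary projection has at least this norm. The reversed Cauchy–Schwarz inequality and $(x,x)\ge2$ give
$$(\omega,x)^2\ge\tfrac16\sum r_ch_c(h_c+1).$$
Now $\rho(K)^2\le\frac32\sum r_ch_c^2\le9(\omega,x)^2$. If $K\supset A_2$, the displayed bound is at least 4.

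Assume next that $x$ is isotropic. Then $(\omega,x)>0$, since $x$ is orthogonal to a root. The vectors $r+jx$, with $r$ in one component and $j\in\mathbb Z$, form an affine root system on which $\omega$ has no zero. It has a base which is positive on $\omega$, and $x$ is a sum of $h_c$ members of this base, counted with multiplicity. Hence $(\omega,x)\ge\max h_c\ge\rho(K)/3$, and also $(\omega,x)\ge2$. $\square$

**4.3 Lemma.** *There is a primitive embedding $T\to E_8$ whose complement contains $A_2$.*

*Proof.* Every $E_6\otimes\mathbb Z_p$ has a summand $2U$, and therefore represents $T$ primitively. The lattice $E_6$ is alone in its genus. So $T$ embeds primitively into $E_6=A_2^\perp$. $\square$

**4.4 Lemma.** *The form $F_K$ vanishes along $H(1/k,\mu)$ if $\rho(K)\le7$ and $k\ge\Delta/15$. The same holds if $\rho(K)=8$ and $k\ge\Delta/12$.*

*Proof.* Let $z^\perp$ be a component, and put $M=z^\perp\cap L$. Then $|\det M|\le2\Delta/k$, and $M'/M$ has at most three generators. Let $N\supset K(-1)$ be the complement of $M$ in $\mathrm{II}_{2,26}$. The form $F_N$ vanishes along the root divisor of $M$. Hence
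$$12+\rho(N)\ge\tfrac12E_M(1,0)\ge\frac{106}{\zeta(8)\sqrt{2\Delta/k}}.$$
This exceeds 19 in the first case and 21 in the second. So $N$ has a root outside $K(-1)$, and this root cuts out $z^\perp$. $\square$

## 5. The mean over all embeddings

Let $\bar F$ be the geometric mean of the $F_K$ over the finitely many primitive embeddings $T\to E_8$. The $\mathrm O(E_8)$-orbits of embeddings correspond to the lattices of one genus, together with an identification of their discriminant group with $A$ [Ni]. The stabilizers are the automorphism groups of these pairs. So our mean is Siegel's mean. We have $K\otimes\mathbb Z_p\cong(2U\oplus T(-1))\otimes\mathbb Z_p$, since ranks, determinants and discriminant forms agree.

From 4.1 and (2) with $s=2$ we obtain:

**5.1 Lemma.** *The form $\bar F$ has weight $12+\bar\rho$, where*
$$\bar\rho=\frac{2\pi^3}{\sqrt\Delta}\prod_p\delta_p,\qquad\delta_p=\delta_p(1,0).$$
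*For $k\ge2$ its order along $H(1/k,\mu)$ is at least $24\pi(1-1/k)^2/\sqrt\Delta\ge6\pi/\sqrt\Delta$.*

We compute $\delta_p$ from (1), where now $P_i$ is the probability that $q(t)\equiv-1\bmod p^i$ for $t\in T$. For odd $p\nmid\Delta$ one finds
$$\delta_p=1-\Bigl(\frac{-\Delta}{p}\Bigr)p^{-3}.$$
For odd $p\mid\Delta$ one has $\delta_p=1+p^{-2}$ if $T$ represents $-1$ modulo $p$, and $\delta_p=1-p^{-2}$ otherwise.

If all values of $q$ on $T$ are even, then $\delta_2=3/4$. Otherwise let $u$ be an odd value. Then $\delta_2$ is as follows.

| $\Delta$ | $\delta_2$ |
|---|---|
| $7\bmod8$ | $7/8$ |
| $3\bmod8$ | $9/8$ |
| $12\bmod16$ | $1$ |
| $8\bmod16$ | $65/64$ if $T$ represents $7\bmod8$, otherwise $63/64$ |
| $0,4\bmod16$, with $u\equiv1\bmod4$ | $15/16$ |
| $0,4\bmod16$, with $u\equiv3\bmod4$ | $17/16$ if $32\nmid\Delta$, at most $35/32$ if $32\mid\Delta$ |

In particular
$$\frac6{\pi^2}\le\prod_p\delta_p\le\frac98\cdot\frac{12}{\pi^2}<1.368.\tag{3}$$

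**5.2 Proposition.** *Assume $\Delta>36$, $T\ne[3,0,4]$ and $\bar\rho<8$. Then $\mathcal H/\Gamma$ is of general type.*

*Proof.* We first treat the boundary. If $\bar\rho\ge3\beta$, put $F=\bar F$. Otherwise take a complement $K_0\supset A_2$ from 4.3 and put $o=\max(2,\rho(K_0)/3)$. Choose the rational number $0<c\le1$ with $(1-c)\bar\rho/3+co=\beta$, and put $F=\bar F^{1-c}F_{K_0}^{\,c}$.

In both cases $F$ has weight at most $12+\max(\bar\rho,3\beta)$ and order at least 1 along the root divisor. By 4.2 and 1.2 it has boundary order at least 1 with respect to $\Gamma$.

It remains to treat the union $Z$ of the other mirrors. If $\bar\rho\ge3\beta$ and $\Delta\le355$, then $F$ has order at least 1 along $Z$ by 5.1, and 2.1 applies.

So we may assume $\bar\rho<3\beta$ or $\Delta\ge356$. In the latter case $\bar\rho<4.5$ by (3). We multiply $F$ by a form of weight $\sigma$ from 3.2. Recall that $k(-1)>9$, and that the two reflections, if they occur, have $k=n-1$ and $k=d$ with product $\gamma^2\Delta/4$.

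a) Let $\beta=2$. Then $k(g)\ge4$ for all $g\ne1$, because $T\ne[3,0,4]$. By 3.1 we have $\operatorname{vw}(Z)<1.2\cdot10^{-4}$. The weight of $F$ is at most 18. We take $\sigma=1.9$, for which $(1+1/\sigma)^{20}<4800$.

b) Let $\beta=1$. At most one $g$ has $k(g)=2$, so $\operatorname{vw}(Z)<0.087/\sqrt\Delta$. If $\bar\rho<3$, then $\sqrt\Delta>4\pi$ by (3). Hence $\operatorname{vw}(Z)<0.007$, and $F$ has weight at most 15. We take $\sigma=4$, for which $(1+1/\sigma)^{20}<87$. If $\Delta\ge356$, then $\operatorname{vw}(Z)<0.0047$, and $F$ has weight less than $16.5$. We take $\sigma=3.4$, for which $(1+1/\sigma)^{20}<174$.

In each case the product has weight less than 20, and 2.1 applies. $\square$

## 6. Small determinants

The inequality $\bar\rho<8$ means $\prod\delta_p<4\sqrt\Delta/\pi^3$. By (3) it holds for $\Delta>112$.

There remain 38 determinants with $36<\Delta\le112$. For each of them we take the largest values of $\delta_2$ and $\delta_3$ allowed by the formulae of section 5, together with
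$$\prod_{p\ge5}\delta_p\le1.0128\prod_{p\mid\Delta,\ p\ge5}\frac{1+p^{-2}}{1+p^{-3}}.$$
This gives $\bar\rho<8$ except for the fifteen determinants of the following table. For these we list all forms up to $\mathrm{GL}(2,\mathbb Z)$. The values of $\bar\rho$ come from the Euler product and have an error less than $0.01$.

| $\Delta$ | forms with their $\bar\rho$ | treated in 6.1 | left over |
|---|---|---|---|
| 39 | [1,1,10], [3,3,4]: 7.73 | | [2,1,5] |
| 40 | | | [1,0,10], [2,0,5] |
| 43 | | | [1,1,11] |
| 44 | [2,2,6]: 6.78 | | [1,0,11], [3,2,4] |
| 48 | [1,0,12], [2,0,6]: 7.50; [4,4,4]: 6.00 | [3,0,4] | |
| 51 | | [1,1,13] | [3,3,5] |
| 52 | | [1,0,13] | [2,2,7] |
| 56 | [1,0,14], [2,0,7]: 7.88; [3,2,5]: 7.95 | | |
| 59 | | [1,1,15], [3,1,5] | |
| 60 | [1,0,15]: 7.43; [2,2,8]: 6.43; [4,2,4]: 5.57 | [3,0,5] | |
| 64 | [1,0,16], [4,4,5]: 7.50; [2,0,8], [4,0,4]: 6.00 | | |
| 67 | | [1,1,17] | |
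| 72 | [1,0,18], [3,0,6]: 6.46 | [2,0,9] | |
| 75 | [1,1,19]: 7.43; [3,3,7]: 6.86 | [5,5,5] | |
| 84 | [1,0,21]: 5.48; [3,0,7]: 6.46; [2,2,11]: 7.76; [5,4,5]: 7.13 | | |

**6.1 Lemma.** *For the forms of the third column, $\mathcal H/\Gamma$ is of general type.*

*Proof.* The two forms of determinant 59 lie in one genus and have $\mathrm O(A)=\{\pm1\}$. So they give the same variety.

We realize $E_8$ as the set of vectors in $\mathbb Z^8\cup(\frac12+\mathbb Z)^8$ with even coordinate sum. The following vectors $t_1,t_2$ define primitive embeddings. The number $\rho(K)$ is found by inspecting the roots $\pm e_i\pm e_j$ and $\frac12(\pm1,\dots,\pm1)$.

| $T$ | $t_1$ | $t_2$ | $\rho(K)$ |
|---|---|---|---|
| [3,0,4] | (2,1,1,0,0,0,0,0) | (0,1,−1,2,1,1,0,0) | 7 |
| [3,0,5] | (2,1,1,0,0,0,0,0) | (0,0,0,3,1,0,0,0) | 7 |
| [2,0,9] | (2,0,0,0,0,0,0,0) | (0,3,2,2,1,0,0,0) | 7 |
| [1,1,13] | (1,−1,0,0,0,0,0,0) | (3,2,2,2,2,1,0,0) | 7 |
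| [1,0,13] | (1,−1,0,0,0,0,0,0) | (2,2,3,2,2,1,0,0) | 7 |
| [1,1,15] | (1,−1,0,0,0,0,0,0) | (2,1,4,2,2,1,0,0) | 7 |
| [1,1,17] | (1,−1,0,0,0,0,0,0) | (3,2,3,3,1,1,1,0) | 7 |
| [5,5,5] | (3,1,0,0,0,0,0,0) | ½(3,1,3,3,3,1,1,1) | 6 |

The form $F_K$ has weight at most 19. By 4.2 its boundary order is at least 2 for $\Gamma_0$, hence at least 1 for $\Gamma$. By 4.1 and 4.4 it vanishes along all mirrors, except possibly those with $1<k(g)<\Delta/15$.

Such a $g$ occurs only in the first three rows, and it is then the reflection along $t_1$. We have $k=2$ or $3$ and $\mu=\pm t_1/k$. In these rows the root $e_1+e_8$ has projection $t_1/k$ to $T'$. Its projection $y$ to $K'$ satisfies $q(y)=1-1/k$. So $F_K$ vanishes along $H(1/k,\mu)$ by 4.1. Now 2.1 applies. $\square$

**6.2 Remark.** *The forms $[1,0,11]$ and $[3,2,4]$ lie in one genus, and both have $G=\{\pm1\}$. They give the same variety and will be counted as one form.*

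From 5.2 and 6.1 we obtain our main result.

**6.3 Theorem.** *Consider a component of the moduli space of manifolds of K3$^{[n]}$-type, $n\ge2$, with a primitive polarization of degree $2d$ and divisibility $\gamma$. It is of general type if $\Delta=4d(n-1)/\gamma^2>36$ and if $T$ does not lie in the genus of one of the forms*
$$[2,1,5],\ [1,0,10],\ [2,0,5],\ [1,1,11],\ [1,0,11],\ [3,3,5],\ [2,2,7].$$
*In particular it is of general type whenever $d(n-1)>13\gamma^2$.*

The variety $\mathcal H/\Gamma$ depends only on the pair $(T,G)$, and only finitely many pairs have $\Delta\le52$. Hence we get:

**6.4 Corollary.** *As $n$, $d$ and $\gamma$ vary, the components which are not of general type fall into finitely many birational classes.*

## 7. A moduli space of Kodaira dimension zero

Now let $T=[3,0,3]$. The vectors $(2,1,1,0,0,0,0,0)$ and $(0,0,0,2,1,1,0,0)$ define a primitive embedding with complement $K=2A_2\oplus2A_1$. So $F_K$ has weight 20.

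**7.1 Proposition.** *A modular form of weight $20j$ which vanishes to order at least $j$ along the root divisor is a constant multiple of $F_K^{\,j}$.*

We follow the poles of the quotient through a chain of subdomains. Successive residues along an arrangement are used by Looijenga in [Lo]. In [FS], weights are compared with virtual weights along a chain of sublattices in order to prove that a form vanishes.

*Proof.* Let $f_0$ be the quotient of the given form by $F_K^{\,j}$, and assume that it is not constant. We suppress the sign of negative definite lattices.

*The chain.* We construct primitive sublattices $K=N_0\subset\dots\subset N_6$ of $\mathrm{II}_{2,26}$ and non-zero meromorphic modular forms $f_i$ on the domains $\mathcal H_i$ of $N_i^\perp$. For a prime divisor $Z\subset\mathcal H_i$ let $b_i(Z)\ge0$ be the pole order of $f_i$. For a set $R$ of pairs of roots let $c_R(Z)$ be the number of its members which cut out $Z$. We write $c(Z)$ if $R$ contains all pairs. At the start we have $b_0\le jc_R$, where $R$ consists of the pairs which are not orthogonal to $K$.

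By Koecher's principle $f_i$ has a pole. Let $\varepsilon_i>0$ be the maximum of $b_i(Z)/c(Z)$. For $i<6$ let $\mathcal H_{i+1}$ be a divisor at which it is attained, and put
$$\rho_{i+1}=c(\mathcal H_{i+1})=\rho(N_{i+1})-\rho(N_i).$$
Let $f_{i+1}$ be the leading Laurent coefficient of $f_i$ along $\mathcal H_{i+1}$. Its weight is that of $f_i$ minus $\varepsilon_i\rho_{i+1}$, so it is negative.

An inequality $b_i\le\varepsilon c_R$ implies $b_{i+1}\le\varepsilon c_R$. To see this, multiply $f_i$ locally by the powers of the linear forms which clear its poles, and restrict. It follows that $\varepsilon_0\ge\dots\ge\varepsilon_6$, and that every pole of every $f_i$ is cut out by a root which is not orthogonal to $K$. Taking for $R$ all pairs except one, we also get the following statement.

$(*)$ Let $r$ be a root orthogonal to $N_i$, and assume that no other pair cuts out $r^\perp\cap\mathcal H_i$. If $r$ cuts out $Z\subset\mathcal H_l$ for some $l\ge i$, then $b_l(Z)\le\varepsilon_i(c(Z)-1)$.

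Put $g_i=\rho_i(\varepsilon_{i-1}/\varepsilon_6-1)\ge0$, and consider on $\mathcal H_6$ the effective divisor
$$Y=\sum_Z\bigl(c(Z)-b_6(Z)/\varepsilon_6\bigr)Z .$$
The divisor $\sum c(Z)Z$ of $F_{N_6}$ has virtual weight $20+\sum\rho_i$. The weight of $f_6$ shows that its polar divisor has virtual weight at least $\varepsilon_6\sum(\rho_i+g_i)$. Hence
$$\operatorname{vw}(Y)+\sum_{i=1}^6g_i\le20.\tag{4}$$
We shall see that this is impossible.

*The lattice $N_6$.* The Dynkin diagram of $N_i$ arises from that of $N_{i-1}$ by adding one node. This node is not isolated, since some new root is not orthogonal to $K$. So the root system of $N_6$ has rank 12 and at most four components. Hence $D=\det N_6\le256$.

The discriminant group has at most six generators. It has at most five if at most one component is not of type $A$. So (2) holds for $N_6^\perp$ with $s=4$, and in the latter case with $s=5$.

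Consider the roots of $N_6^\perp$ which are primitive in the dual lattice. Their hyperplanes are cut out by no other roots, so they have multiplicity one in $Y$. Their virtual weight is at least
$$V:=\frac{(2\pi)^8}{2\cdot7!\,\zeta(s)\sqrt D}.$$
We have $V>222.6/\sqrt D$ for $s=4$ and $V>232.3/\sqrt D$ for $s=5$. Thus (4) excludes $D\le120$, and it excludes $3A_4$. This disposes of all cases with at most three components, and of all cases where $N_6$ is not generated by its roots.

So all $N_i$ are root lattices with four components, and each step enlarges one component.

*Two further contributions.* Suppose that the $i$-th step turns $A_{p-2}$ into $A_{p-1}$, where $p\ge3$. We use the standard coordinates, with $e_p$ as the new one. Then $\rho_i=p-1$.

a) Assume that the next step which affects this component, say the $l$-th, turns it into $A_p$. Then $\mathcal H_l$ is cut out of $\mathcal H_{l-1}$ by $p$ pairs of roots. One of them is $\pm(e_p-e_{p+1})$, which satisfies the hypothesis of $(*)$ for $N_{i-1}$. Hence $p\,\varepsilon_{l-1}\le(p-1)\varepsilon_{i-1}$. This gives $g_i\ge1$.

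b) Assume that no later step affects this component. Let $x\in A_{p-1}'$ be the projection of $e_p$. It is orthogonal to $N_{i-1}$. Consider the primitive vectors $z$ of $(N_6^\perp)'$ for which $x+z$ is a root. They satisfy $q(z)=-(p+1)/2p$, and their class has order $p\ge3$. So the union of the $z^\perp$ has virtual weight at least
$$C_p=2V\Bigl(\frac{p+1}{2p}\Bigr)^7 .$$
Each $z^\perp$ is cut out by exactly $p$ pairs $\pm(x'+z)$, where $x'$ runs through the minimal vectors in the class of $x$. We apply $(*)$ to $x+z$ and $N_{i-1}$. It shows that $z^\perp$ has multiplicity at least $\max(0,1-g_i)$ in $Y$. These divisors and $g_i$ therefore contribute together at least $\min(1,C_p)$ to (4). They are different for different components, and different from the divisors counted in $V$.

Thus a component $A_{p-1}$ of $N_6$ which was enlarged $t\ge1$ times contributes at least $t-1+\min(1,C_p)$, where $p\le t+3$. A component of type $D$ or $E$ which grew from $A_1$ has passed through $A_2$ and $A_3$. By a) it contributes at least 1.

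*The cases.* If $N_6=4A_3$, then $V>14.5$ and $C_4>1$. The left side of (4) exceeds $20.5$.

In all other cases we shall find $V>14.9$. Then $C_3,C_4>1$, $C_5>0.83$, $C_6>0.68$, and $C_p>0.48$ for $p\le9$. Hence $t-1+\min(1,C_p)\ge0.87t$.

Let $a$ be the number of components which are not of type $A$. Let $u$ be the number of steps spent on the components of type $A$, plus the number of the other components which grew from $A_1$. The left side of (4) is at least $V+0.87u$. The components of type $A$ have total rank $6-2a+u$, and the others have rank at least 4 and determinant at most 4. Since $D>120$, only the following possibilities remain.

| $a$ | $u$ | $D\le$ | $V>$ | $V+0.87u>$ |
|---|---|---|---|---|
| 0 | 6 | 240 | 14.9 | 20.1 |
| 1 | 4 | 192 | 16.7 | 20.1 |
| 1 | 3 | 144 | 19.3 | 21.9 |
| 2 | 2 | 144 | 18.5 | 20.2 |

Each of them contradicts (4). $\square$

**7.2 Theorem.** *Every component with $T=[3,0,3]$ has Kodaira dimension zero. This applies in particular to the moduli space of eightfolds of K3$^{[4]}$-type with a polarization of degree 6 and divisibility 1.*

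*Proof.* For $g\ne1$ we have $k(g)\in\{3,6,9\}$. By 4.1 and 4.4 the form $F_K$ vanishes along all mirrors. By 4.2 and 1.2 it has boundary order at least 1 with respect to $\Gamma$. So the Kodaira dimension is non-negative by 2.1.

Conversely, a $j$-canonical form on a smooth model defines a modular form of weight $20j$ which vanishes to order at least $j$ along the mirrors. By 7.1 all plurigenera are at most one. $\square$

## 8. Final remark

We have not determined the Kodaira dimension for the seven forms in 6.3, nor for the forms with $\Delta\le36$ other than $[3,0,3]$. Several of the smallest ones give unirational varieties, see the list in [BBBF]. For $[1,0,9]$ and $[1,0,11]$ the Kodaira dimension is non-negative [GHS3]. By 6.3 and 7.2, the largest $\Delta$ for which some component is not of general type lies between 36 and 52.

## References

[BBBF] Barros, I., Beri, P., Brakkee, E., Flapan, L.: *Kodaira dimension of moduli spaces of hyperkähler varieties,* Algebraic Geometry **13**, 108–153 (2026)

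[Bo] Borcherds, R.: *Automorphic forms on $\mathrm O_{s+2,2}(\mathbb R)$ and infinite products,* Invent. Math. **120**, 161–213 (1995)

[BKPS] Borcherds, R., Katzarkov, L., Pantev, T., Shepherd-Barron, N.: *Families of K3 surfaces,* J. Algebraic Geom. **7** (1998)

[BK] Bruinier, J., Kuss, M.: *Eisenstein series attached to lattices and modular forms on orthogonal groups,* Manuscripta Math. **106** (2001)

[BKü] Bruinier, J., Kühn, U.: *Integrals of automorphic Green's functions associated to Heegner divisors,* Int. Math. Res. Not. (2003)

[FS] Freitag, E., Salvati Manni, R.: *Modular forms for the even unimodular lattice of signature (2,10),* J. Algebraic Geom. **16** (2007)

[GHS1] Gritsenko, V., Hulek, K., Sankaran, G.K.: *The Kodaira dimension of the moduli of K3 surfaces,* Invent. Math. **169** (2007)

[GHS2] Gritsenko, V., Hulek, K., Sankaran, G.K.: *Hirzebruch–Mumford proportionality and locally symmetric varieties of orthogonal type,* Doc. Math. **13** (2008)

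[GHS3] Gritsenko, V., Hulek, K., Sankaran, G.K.: *Moduli spaces of irreducible symplectic manifolds,* Compos. Math. **146** (2010)

[Ku] Kudla, S.: *Integrals of Borcherds forms,* Compos. Math. **137** (2003)

[Lo] Looijenga, E.: *Compactifications defined by arrangements II,* Duke Math. J. **119** (2003)

[Ma1] Ma, S.: *On the Kodaira dimension of orthogonal modular varieties,* Invent. Math. **212** (2018)

[Ma2] Ma, S.: *Irregular cusps of orthogonal modular varieties,* Canad. J. Math., arXiv:2101.02950

[Mar] Markman, E.: *A survey of Torelli and monodromy results for holomorphic-symplectic varieties,* in: Complex and Differential Geometry, Springer (2011)

[Ni] Nikulin, V.V.: *Integral symmetric bilinear forms and some of their applications,* Math. USSR Izv. **14** (1980)

[Si] Siegel, C.L.: *Über die analytische Theorie der quadratischen Formen,* Ann. of Math. **36** (1935)

[Ve] Verbitsky, M.: *Mapping class group and a global Torelli theorem for hyperkähler manifolds,* Duke Math. J. **162** (2013)

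[We] Weil, A.: *Sur la formule de Siegel dans la théorie des groupes classiques,* Acta Math. **113** (1965)
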